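\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{notation*}{Notation}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\cInd}{c-Ind}
\DeclareMathOperator{\Nr}{Nr}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\BC}{BC}
\DeclareMathOperator{\diag}{diag}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\LL}{\mathrm{LL}}
\newcommand{\JL}{\mathrm{JL}}
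\newcommand{\La}{\Lambda}
\newcommand{\Lb}{\overline{L}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\Hc}{H_{\mathrm c}}
\newcommand{\RG}{R\Gamma_{\mathrm c}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bZ}{\mathbf{Z}}

\begin{document}
\title{On non-abelian Lubin--Tate theory for quadrics\\ over an arbitrary local field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Lubin--Tate curve of infinite level is a quadric in a perfectoid
polydisc. We attach such a quadric, of dimension $n-1$, to every
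skew-hermitian space of rank $n$ over the quaternion division algebra over
a non-archimedean local field, and we determine its cohomology with compact
support in all degrees and with integral coefficients. The middle
cohomology realizes the theta correspondence for the quaternionic unitary
group together with the local Langlands correspondence for $\GL(2)$. The
case of the hyperbolic plane is the non-abelian Lubin--Tate theory for
$\GL(2)$. There is no assumption on the characteristic or on the residue
characteristic. The proof is purely local, except for the identification
of the primitive parameters, which exist only in residue characteristic two.
\end{abstract}

\section{Introduction}
Let $F$ be a non-archimedean local field of residue characteristic $p$, and
let $D$ be the quaternion division algebra over $F$. The non-abelian
Lubin--Tate theory (NALT) for $\GL(2)$ describes the first cohomology of the
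Lubin--Tate curve in terms of the local Langlands correspondence (LLC) and
the local Jacquet--Langlands correspondence (LJLC). It was proved by global
methods, in \cite{Ca} when $F$ has characteristic zero and in \cite{Bo} when
$F$ has characteristic $p$ (see also \cite{HT}). The part concerning the LJLC
has a local proof by \cite{St} and \cite{Mi}. Tsushima \cite{Ts} gave a
purely local proof of the whole statement for $F$ of odd characteristic, by
computing the reductions of affinoids near CM points.

There are further local results on the LLC part. The representations of
depth zero are treated in \cite{Yo}, and those of conductor three, for any
$p$, in \cite{IT1}. Cotner and Feng \cite{CF} compare, by a local method,
the Fargues--Scholze parameters of tame cuspidal representations with
explicit parameters; for $\GL(2)$ their hypothesis is that $p$ is odd.
Affinoids in Lubin--Tate spaces of larger height are studied in \cite{BW},
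\cite{Mi2} and \cite{On}, among other papers.

In this paper we show that the main theorem of \cite{Ts} is one case of a
theorem on quadrics of any dimension. Let $\bH$ and $\bT$ be the universal
covers of the one-dimensional formal $\cO_F$-modules of heights two and one.
By Weinstein \cite{We}, a connected component of the Lubin--Tate curve of
infinite level is given in $\bH^2$ by an equation $\delta(x_1,x_2)=t$, where
$\delta\colon\bH^2\to\bT$ is an alternating pairing. We replace $\delta$ by
any non-degenerate quadratic map $f\colon\bH^n\to\bT$, and consider the
quadric
\[
\bQ=\{v\in\bH^n\mid f(v)=t\}.
\]
If the characteristic is not two, such maps $f$ correspond to the
non-degenerate skew-hermitian spaces of rank $n$ over $D$. The group $G$ of
similitudes of $f$ is a form of $\mathrm{GO}(2n)$.

Our main result is Theorem \ref{main}. Apart from the fundamental class, the
cohomology of $\bQ$ lies in degree $n-1$, and it has no torsion. It gives a
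representation $\cU$ of $G\times W_F$. The irreducible $G$-quotients of $\cU$
are exactly the non-zero theta lifts $\Theta(\rho)$ of the irreducible
representations $\rho$ of $D^\times$. If $\rho=\JL(\pi)$ with $\pi$ cuspidal
and $\Theta(\rho)\neq0$, we have
\[
\Hom_G\bigl(\cU,\Theta(\rho)\bigr)\simeq\LL(\pi)^\vee .
\]
Thus the Galois representations which occur have dimension at most two,
whatever the dimension of $\bQ$ is. For $f=\delta$ the formula is the NALT for
$\GL(2)$. For $n=1$ the quadric is governed by the Lubin--Tate theory of a
quadratic extension. To our knowledge, the cohomology of the other quadrics
has not been computed before.

In \S\ref{s2} and \S\ref{s3} we define the quadrics and the groups acting on
them. We also prove the Howe duality which we need. In characteristic
different from two it is known by \cite{GS}; our proof is a simple case of
the method of Rallis \cite{Ra}, and includes characteristic two. In
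\S\ref{s4} we collect facts on \'etale cohomology. In \S\ref{s5} we state
the main theorem and reduce it to three propositions, which are proved in
\S\ref{s6}.

We use no affinoids. Instead we apply to $Rf_!$ of the constant sheaf the
Fourier transform on $\bT$ of Ansch\"utz and Le Bras \cite{ALB}, who already
observed that the rank of this transform is related to formal degrees for
$D^\times$. The key point is Proposition \ref{weil}: the result is the sheaf
attached to a Weil representation of $G$ and $D^\times$. The idea of
obtaining a Weil representation from a geometric Gauss sum is familiar over
finite fields and function fields (cf.\ \cite{IT2}, \cite{Ly1}). In
\S\ref{s63} we identify the Galois representation for every dihedral $\pi$,
wildly ramified or not. That computation is modelled on the action of Hecke
operators on theta sheaves in \cite{Ly2}.

We point out two limitations. If $p=2$ and $\LL(\pi)$ is primitive, we prove
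locally that all the quadrics give the same Galois representation as the
Lubin--Tate curve, but we quote \cite{Ca} and \cite{Bo} to know that it is
$\LL(\pi)$. This is the only use of those global results. Secondly, a theta
correspondence depends on the choice of a Weil representation among its
twists by characters. We use the one which the geometry provides. We
describe the resulting correspondence for $n=1$ and for $f=\delta$, but we do
not compare our choice with the splittings in the literature in general.

\begin{notation*}
Let $\mathbb F_q$ be the residue field of $F$, let $C$ be a completed
algebraic closure of $F$, and let $k$ be the residue field of $C$. The Artin
map $a_F\colon W_F\to F^\times$ sends a geometric Frobenius to a prime
element, and we use it to view characters of $F^\times$ as characters of
$W_F$. We write $b\mapsto\bar b$ for the conjugation of $D$, and $D^1$ for
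the kernel of $\Nrd$. For a separable quadratic extension $E/F$, the notations
$\bar e$ and $E^1$ have the same meaning.

Let $\ell\neq p$ be a prime. Let $L$ be a finite extension of the completion
of $\mathbb Q_\ell^{\rm ur}$ containing $q^{1/2}$, which we enlarge when
necessary. We fix $\Lb\simeq\mathbb C$ such that $q^{1/2}>0$. Let $\fo$ be
the ring of integers of $L$, let $\lambda$ be a prime element of it, and put
$\La=\La_m=\fo/\lambda^m$. We fix a non-trivial smooth character
$\psi\colon F\to\fo^\times$. For a smooth $F$-module $M$, we write $M_\psi$
for the largest quotient on which $F$ acts by $\psi$.
\end{notation*}

\section{Quadrics}\label{s2}
\subsection{Preliminary on Banach--Colmez spaces}
We work with v-sheaves on the category of perfectoid spaces $S$ over $k$. A
\emph{bundle} means the family of vector bundles on the Fargues--Fontaine
curves $X_S$ attached to an isocrystal over $k$. For a bundle $\mathcal V$,
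let $\BC(\mathcal V)$ be the sheaf $S\mapsto H^0(X_S,\mathcal V)$. We put
$\cE=\cO(1/2)$, so that $\mathrm{End}(\cE)=D$, and fix an isomorphism
$\delta\colon\bigwedge^2\cE\simeq\cO(1)$. We have
$\delta(bx,y)=\delta(x,\bar by)$ for $b\in D$. We set
\[
\bT=\BC(\cO(1)),\quad \bT^*=\bT\setminus\{0\},\quad
\bH=\BC(\cE),\quad \bY=\bH\setminus\{0\}.
\]
Let $\bT^\vee$ be the sheaf of extensions of $\cO(1)$ by $\cO$. For an
extension $\xi$ of a bundle by $\cO$ and a section $s$ of that bundle, let
$\langle\xi,s\rangle$ be the $F$-torsor of the lifts of $s$. It is additive
in $\xi$ and in $s$. We recall the following facts from
\cite[\S II.2, \S II.3]{FS}.
\begin{itemize}
\item[(B1)] For $r\geq1$, the sheaf $\BC(\cO(1/r))$ is the universal cover
$\Spd k[[y^{1/p^\infty}]]$ of the one-dimensional formal $\cO_F$-module of
height $r$. Over a perfectoid base it is a perfectoid open disc. In
particular $\bY=\Spa k((y^{1/p^\infty}))$, and some prime element of $D$ acts
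on it by $y\mapsto y^q$.
\item[(B2)] We have $\bT^*=\Spd\widehat{F^{\rm ab}}$, with the action of
$F^\times$ given by the Lubin--Tate theory. The zero divisor of
$t\in\bT^*(S)$ is the corresponding untilt of $S$. We write $\mathcal V|_t$
for the restriction of $\mathcal V$ to it, and also for the associated vector
group. The map $\bT_S\to\cO(1)|_t$ is a torsor under $F\simeq Ft$.
\item[(B3)] A point $y$ of $\bY$ vanishes nowhere, and gives an extension
\[
\xi_y\colon\quad0\to\cO\xrightarrow{\ y\ }\cE
\xrightarrow{\delta(\cdot,y)}\cO(1)\to0 .
\]
The map $y\mapsto\xi_y$ is a $D^1$-torsor $\bY\to\bT^\vee\setminus\{0\}$.
\end{itemize}
Note that $\langle\xi_y,s\rangle=\{x\in\bH\mid\delta(x,y)=s\}$, and that
$\xi_{dy}=\Nrd(d)^{-1}\xi_y$ for $d\in D^\times$.

\subsection{Quadratic bundles}
\begin{definition}
A \emph{quadratic bundle of size $n$} is a bundle $V\simeq\cE^n$ with a
quadratic form $f\colon V\to\cO(1)$ whose polar form
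$B(v,v')=f(v+v')-f(v)-f(v')$ is perfect. Let $G$ be the group of the
automorphisms $g$ of $V$ such that $f\circ g=\nu(g)f$ with
$\nu(g)\in F^\times$, and put $U=\ker\nu$.
\end{definition}

Put $W=\Hom(\cE,V)$, a right $D$-vector space of dimension $n$. For $w\in W$
we define $w^*\colon V\to\cE$ by $\delta(w^*v,y)=B(v,wy)$. Then
$h(w,w')=w^*w'\in D$ is a non-degenerate skew-hermitian form. The bundle of
the $\cO(1)$-valued quadratic forms on $\cE$ is
$\mathcal End(\cE)/\cO=(D/F)\otimes_F\cO$. Hence there is a unique
$\mu(w)\in D/F$ such that $f(wy)=\delta(\mu(w)y,y)$, and we have
\begin{equation}\label{mu}
\begin{gathered}
\mu(w+w')=\mu(w)+\mu(w')+h(w,w'),\qquad \mu(wd)=\bar d\mu(w)d,\\
h(w,w)=b-\bar b\quad\text{for any lift $b\in D$ of $\mu(w)$}.
\end{gathered}
\end{equation}
Thus a quadratic bundle is the same as a non-degenerate quadratic module
$(W,h,\mu)$ over $D$ in the sense of \cite{HO}, with form parameter $F$. If
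the characteristic is not two, $\mu$ is determined by $h$.

\begin{lemma}\label{lines}
{\rm 1.} Every quadratic bundle is an orthogonal sum of ones of size one.\\
{\rm 2.} The map $\nu\colon G\to F^\times$ is surjective.\\
{\rm 3.} Over $\bT^*$, the bundle $V|_t$ is a direct sum of two isotropic
subbundles.
\end{lemma}
\begin{proof}
If $h(w,w)=0$ for all $w$, every value of $h$ is fixed by the conjugation,
which forces $W=0$. Hence the first assertion follows by induction, and we
may assume that $V=\cE$ and $f(y)=\delta(by,y)$ with $b\neq\bar b$. Then
$E=F[b]$ is a separable quadratic extension. Since
$f(gy)=\Nrd(g)\delta(g^{-1}bgy,y)$, the group $G$ is the normalizer
$E^\times\sqcup E^\times j$ of $E^\times$ in $D^\times$. We have $\nu=\Nrd$ on
$E^\times$, and $\nu(j)=-\Nrd(j)=j^2$ is not a norm from $E$. So $\nu$ is
surjective and $U=E^1$. By (B2) the polynomial of $b$ splits on the divisor
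of $t$, and the two eigenlines of $b$ are isotropic.
\end{proof}

The inclusion $F^{\rm ab}\subset C$ gives a point of $\bT^*(C^\flat)$. Over
the base $\Spa C^\flat$ the letter $t$ always denotes this point, and the
subscript $C$ denotes the base change to $\Spa C^\flat$.

\begin{definition}
We put $\bQ_V=\{v\in\BC(V)_C\mid f(v)=t\}$.
\end{definition}
This is the zero locus of one function on a perfectoid open polydisc of
dimension $n$.

\begin{example}\label{ex}
1. The \emph{hyperbolic plane} is $V_0=\mathcal Hom(\cO^2,\cE)=\cE^2$ with
$f=\delta$. Here $G=(\GL_2(F)\times D^\times)/F^\times$ acts by
$\alpha\mapsto d\alpha g^{-1}$, and $\nu(g,d)=\Nrd(d)/\det(g)$. We write
$\bM$ for $\bQ_{V_0}$. It is the Lubin--Tate curve (cf.\ \S\ref{s43}).

2. Let $E/F$ be a separable quadratic extension. The Fargues--Fontaine curve
of $E$ is $X_S\otimes_FE$. The direct image $V_E$ of its line bundle
$\cO(1)$, with the norm form $\Nr$, is a quadratic bundle of size one. The
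quadric $\bQ_{V_E}$ is a torsor under $E^1$.

3. The bundle $\bigwedge^2\cO(1/4)$ with the Pfaffian has size three. The
multiplicative group of a central division algebra of degree four acts on it
by similitudes.
\end{example}

\section{Group action}\label{s3}
All groups act on the left, and they act on cohomology by push-forward.

\subsection{Action of the Weil group}\label{s31}
For $\sigma\in W_F$, let $\sigma'$ be the automorphism of $C^\flat$ which is
the composite of $\sigma$ with the power of the $q$-th power map making it
$k$-linear. By (B2) we have $\sigma'(t)=a_F(\sigma)t$. Hence
\[
\Gamma_V=\{(g,\sigma)\in G\times W_F\mid\nu(g)a_F(\sigma)=1\}
\]
acts on $\bQ_V$ by $g\times\Spa(\sigma'^{-1})$. Similarly, the divisor of a
point $r_0\in\bQ_{V_E}(C^\flat)$ determines an embedding $E\subset C$, and
(B2) for $E$ gives
\begin{equation}\label{lte}
\sigma'(r_0)=a_E(\sigma)r_0\qquad(\sigma\in W_E).
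\end{equation}

If $M$ is a representation of a group equipped with a similitude character
$\nu$, we put $M(j)=M\otimes|\nu|^{-j}$ for $j\in\frac12\mathbb Z$. For
$\Gamma_V$ this is the usual Tate twist.

\subsection{The Heisenberg group}\label{s32}
We put
\[
N=\{(w,b)\in W\times D\mid b\bmod F=\mu(w)\},
\]
with the product $(w,b)(w',b')=(w+w',b+b'+h(w,w'))$. By \eqref{mu} this is a
central extension of $W$ by $F$. The commutator pairing is $\Trd\circ h$,
which is non-degenerate, and $(w,b)^{-1}=(-w,-\bar b)$. The group $N$ acts on
$\cE\oplus V\oplus\cE$ by
\begin{equation}\label{act}
(w,b)\cdot(x,v,y)=(x+w^*v+by,\ v+wy,\ y),
\end{equation}
and it preserves the quadratic form $\tilde f(x,v,y)=f(v)-\delta(x,y)$. The
group
\[
R=\{(g,d)\in G\times D^\times\mid\nu(g)=\Nrd(d)\}
\]
acts by $(x,v,y)\mapsto(dx,gv,dy)$, multiplying $\tilde f$ by $\nu(g)$. It
normalizes $N$, and acts on it by $(w,b)\mapsto(gwd^{-1},dbd^{-1})$.

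We recall the Stone--von Neumann theorem. Let $A_0\subset N$ be the inverse
image of a lattice which is self-dual for $\psi\circ\Trd\circ h$. Extend
$\psi$ to a smooth character of $A_0$, and let $\cS_\psi$ be its compact
induction to $N$, over $\fo$. A smooth $\fo[N]$-module with central character
$\psi$ is the direct sum of its eigenspaces for $A_0$, and $N/A_0$ permutes
the extensions of $\psi$ simply transitively. Hence the module is
$\cS_\psi\otimes M$ for an $\fo$-module $M$ depending functorially on it. We
have $(\cS_\psi\otimes\cS_{\psi^{-1}})_N\simeq\fo$. If a closed subgroup
$A\subset N$ maps isomorphically onto a Lagrangian subspace of $W$, then
$\cS_\psi$ is isomorphic to the Schr\"odinger model $\cInd_{AF}^N\psi$, and
the evaluation at the identity gives $(\cS_\psi)_A\simeq\fo$.

\begin{definition}
A \emph{Weil representation} is an extension $\omega$ of $\cS_\psi$ to a
smooth representation of $N\rtimes R$. For an irreducible smooth
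representation $\rho$ of $D^\times$ over $\Lb$, we put
$\Theta(\rho)=(\omega\otimes\rho)^{D^1}$. This is a representation of
$R/D^1=G$.
\end{definition}
Two Weil representations differ by a character of $R$. Their existence is
proved in \S\ref{s61}, independently of the next subsection.

\subsection{Howe duality}
\begin{proposition}\label{howe}
Let $\omega$ be a Weil representation, with scalars extended to $\Lb$.\\
{\rm 1.} The restriction of $\omega$ to $U$ is admissible and semisimple.\\
{\rm 2.} Each $\Theta(\rho)$ is zero or irreducible. If it is non-zero, it
determines $\rho$.
\end{proposition}
\begin{proof}
Write $\omega=\bigoplus_\kappa\kappa^\vee\otimes\Theta(\kappa)$, where
$\kappa$ runs through the irreducible representations of $D^1$. We first show
\begin{equation}\label{hd}
\dim\Hom_U(\Theta(\kappa),\Theta(\kappa'))\leq\dim\Hom_{D^1}(\kappa,\kappa').
\end{equation}
Consider the locally constant functions $\phi$ on $N$ with central character
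$\psi^{-1}$ and with compact support modulo $F$. The map
$\phi\mapsto\omega(\phi)$ identifies their space with
$\omega\otimes\omega^\vee$, where $\omega^\vee$ is the $N$-smooth dual. It
suffices to prove that the $D^1\times D^1$-equivariant map
\[
(\omega\otimes\omega^\vee)_U\to C^\infty(D^1),\qquad
\phi\mapsto\bigl(d\mapsto\tr(\omega(\phi)\omega(d))\bigr)
\]
is injective. Let $\phi$ be sent to zero. Taking $d=1$, we see that $\phi$
vanishes on the center $F$.

Let $d\neq1$. The non-zero distribution
$\phi\mapsto\tr(\omega(\phi)\omega(d))$ is invariant under the twisted
conjugations $z\mapsto uz\,d(u)^{-1}$ with $u\in N$. These are transitive on
$W$, because $1-\bar d$ is invertible. So the distribution is a non-zero
multiple of the unique function with central character $\psi$ which equals
$1$ on all the elements
\[
u\,d(u)^{-1}=\bigl(w(1-\bar d),\ b-d\bar b\bar d-(b-\bar b)\bar d\bigr),
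\qquad u=(w,b)\in N .
\]
Put $c=(1-\bar d)^{-1}$. Then $\Trd(c)=1$, and the reduced trace of $c$ times
the last coordinate above is $\Trd(b-\bar b)=0$. Hence the function is
$(w,b)\mapsto\psi(\Trd(cb))$. Every $c\in D$ of reduced trace $1$ arises in
this way, from $\bar d=-\bar c/c$.

The map $N\setminus F\to D$, $(w,b)\mapsto b$, is a submersion by \eqref{mu}.
By the Fourier inversion on $D/F$, we conclude that the integral of $\phi$
over each fiber vanishes. Each non-empty fiber is one $U$-orbit by Witt's
theorem \cite[\S6.2]{HO}. Therefore $\phi$ is zero in the $U$-coinvariants by
the localization principle \cite[1.4]{Bn}. This proves \eqref{hd}.

If $n=1$, the group $U=E^1$ is compact and abelian. By \eqref{hd} the non-zero
$\Theta(\kappa)$ are distinct characters, so that $\omega$ is admissible. In
general, by Lemma \ref{lines}.1, the restriction of $\omega$ to a subgroup
$E_1^1\times\dots\times E_n^1$ of $U$ is a twist of a tensor product of such
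representations, and hence is admissible. The $N$-invariant inner product on
$\omega$ is preserved by $U$ up to scalars. So the orthogonal complement of a
$U$-stable subspace is $U$-stable, and the first assertion follows.

Thus the non-zero $\Theta(\kappa)$ are irreducible and distinct. Since
$R\to D^\times$ is surjective, the set of these $\kappa$ is stable under
$D^\times$. If $\Theta(\rho)\neq0$, it therefore contains all the constituents
of $\rho|_{D^1}$. Then the $U$-stable subspaces of $\Theta(\rho)$ correspond
to the $D^1$-stable subspaces of $\rho$, and
$\Hom_U(\Theta(\rho),\Theta(\rho'))=\Hom_{D^1}(\rho,\rho')$. Both
identifications respect the action of $G/U=F^\times=D^\times/D^1$. The second
assertion follows.
\end{proof}

\section{Preliminaries on \'etale cohomology}\label{s4}
\subsection{Torsors}
We use the formalism of \cite{Sc}, in particular the base change theorem and
the K\"unneth formula. For $\varphi\colon X\to S$ we write $\RG(X/S,-)$ and
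$\Hc^i(X/S,-)$ for $R\varphi_!$ and $R^i\varphi_!$. We omit $S$ when it is
clear, and we omit the coefficient when it is $\La$.

Let $P\to X$ be a torsor under a locally pro-$p$ group $\Delta$. A smooth
$\La[\Delta]$-module $\kappa$ defines a sheaf $\cF_\kappa$ on $X$. For an open
pro-$p$ subgroup $K$ and $\kappa=\cInd_K^\Delta\La$, we have
$\Hc^i(X,\cF_\kappa)=\Hc^i(P/K)=\Hc^i(P)^K$. If $\Delta$ is an increasing
union of open pro-$p$ subgroups, as $F$ and $N$ are, then the functor of
coinvariants is exact, and a Haar measure gives
$\Hc^i(P)_\Delta\simeq\Hc^i(X)$. For an $F$-torsor $P$, let $\cL(P)$ be the
sheaf of rank one defined by $\psi$, normalized so that
$\Hc^i(X,\cL(P))=\Hc^i(P)_\psi$.

\subsection{Orthogonality relations}
For a bundle of affine spaces of dimension $r$ over the divisor of $t$, the
trace map identifies $\RG$ with $\La(-r)[-2r]$. Here the sheaf $\La(-r)$ comes
from $\bT^*/F^\times$. It is constant on $\bT^*$, and $a\in F^\times$ acts on
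it by $|a|^r$, in agreement with \S\ref{s31}.

\begin{lemma}\label{disc}
We have $G$-equivariant isomorphisms $\RG(\BC(V))\simeq\La(-n)[-2n]$ and
$\RG(\bT^\vee)\simeq\La(-1)[-2]$, where $G$ acts on $\bT^\vee$ through
$\nu^{-1}$.
\end{lemma}
\begin{proof}
Since $\BC(V)$ is a polydisc, its cohomology has rank one and lies in degree
$2n$. For $n=1$, the group $\cO_D^\times$ acts trivially on it, and
$y\mapsto y^q$ acts by $q^{-1}$. A character of $\GL_n(D)$ is determined by
its restriction to $\GL_1(D)$. Hence $g$ acts by $|\Nrd g|=|\nu(g)|^n$.

Over a base with a point $t$ of $\bT^*$, the sequence
$0\to\cO(-1)\to\cO\to\cO|_t\to0$ presents $\bT^\vee$ as the quotient of the
affine line $\cO|_t$ by $F$. Translations preserve the trace map, so the
cohomology of $\bT^\vee$ has rank one and lies in degree two. By (B3) it is
the group of $D^1$-coinvariants of $\Hc^2(\bY)=\Hc^2(\bH)$, which determines
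the action.
\end{proof}

\begin{lemma}\label{orth}
Let $t\in\bT^*(S)$, and let $\cL_t$ be the sheaf attached to the torsor
$\bT_S\to\cO(1)|_t$.\\
{\rm 1.} We have $\RG(\cO(1)|_t,\cL_t)=0$ and
$\RG(\bT^\vee,\cL(\langle\cdot,t\rangle))=0$.\\
{\rm 2.} If $\xi$ is a non-split extension of $\cE$ by $\cO$ over a geometric
point, then $\RG(\bH,\cL(\langle\xi,\cdot\rangle))=0$.\\
{\rm 3.} Let $I$ and $I'$ be vector bundles of rank $r$ on the divisor of $t$.
Let $\varphi\colon I\oplus I'\to\cO(1)|_t$ be a non-degenerate quadratic form
vanishing on $I$ and $I'$. Then the restriction to $I'$ gives
$\RG(I\oplus I',\varphi^*\cL_t)\simeq\La(-r)[-2r]$.
\end{lemma}
\begin{proof}
In 2, the middle term of $\xi$ has degree one and non-negative slopes. It has
no summand $\cO$, because $\Hom(\cE,\cO)=0$. So it is $\cO(1/3)$. The total
spaces of the three torsors in 1 and 2 are therefore $\bT$, $\cO|_t$ and
$\BC(\cO(1/3))$. Each is a disc or an affine line, on whose cohomology the
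translations act trivially. Hence the $\psi$-quotients vanish. In 3, the
direct image to $I$ is supported on the zero section by 1.
\end{proof}

\subsection{Review on the Lubin--Tate curve}\label{s43}
By \cite[\S2.7]{We} and \cite{St2}, the space $\bM$ is the limit of a
compatible system of connected components of the Lubin--Tate curves over $C$.
The Galois group of this tower is $\SL_2(\cO_F)$, and the action of
$\Gamma_{V_0}$ on the cohomology is the usual one. In particular we have
\begin{equation}\label{conn}
\Hc^i(\bM)=0\quad(i\neq1,2),\qquad\Hc^2(\bM)=\La(-1).
\end{equation}
For an open pro-$p$ subgroup $K\subset\SL_2(F)$, the $\La$-module
$\Hc^1(\bM)^K$ is finitely generated, by \cite{Be} and the Poincar\'e duality.

Let $\cU_{\rm c}$ be the local fundamental representation of
$\GL_2(F)\times D^\times\times W_F$, normalized as in \cite[\S5.2]{Ts}. By
\cite[Theorem 2.5.2]{St} and \cite[Theorem 3.7]{Mi}, for an irreducible
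cuspidal representation $\pi$ of $\GL_2(F)$ we have
\begin{equation}\label{sm}
\Hom_{\GL_2(F)}(\cU_{\rm c},\pi)\simeq\JL(\pi)^{\oplus2}
\end{equation}
as representations of $D^\times$. This local result is also an input of
\cite{Ts}.

\section{Statement of main theorem}\label{s5}
\subsection{Local fundamental representation}
Let $V$ be a quadratic bundle of size $n\geq1$. We put
\[
\Hc^i(\bQ_V,\fo)=\varinjlim_K\varprojlim_m\Hc^i(\bQ_V,\La_m)^K,
\]
where $K$ runs through the open pro-$p$ subgroups of $U$. We write
$\widetilde H_{\rm c}^{n-1}$ for $\Hc^{n-1}$ if $n\geq2$. If $n=1$, it means the
submodule of $\Hc^0$ consisting of the functions whose integral over the
$E^1$-torsor $\bQ_V$ is zero; the Haar measure is normalized so that an open
pro-$p$ subgroup has volume one.

\begin{definition}
We put
\[
\cH_V=\widetilde H_{\rm c}^{n-1}(\bQ_V,\fo)\otimes_\fo\Lb\Bigl(\frac{n-1}2\Bigr),
\qquad\cU_V=\cInd_{\Gamma_V}^{G\times W_F}\cH_V .
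\]
\end{definition}
As a representation of $G$, the latter is the smooth compact induction
$\cInd_U^G\cH_V$. By \S\ref{s43} we have $\cU_{V_0}=\cU_{\rm c}$.

Let $F$ act on $\bM$ by $(x,y)\mapsto(x+ay,y)$, and put
\[
\cK_\La=\Hc^1(\bM,\La)_{\psi^{-1}},\qquad
\cK=\Bigl(\varinjlim_{K}\varprojlim_m\cK_{\La_m}^{K}\Bigr)\otimes_\fo\Lb,
\]
where $K$ runs through the open normal pro-$p$ subgroups of $D^1$. The pairs
$(d,\sigma)\in D^\times\times W_F$ with $\Nrd(d)a_F(\sigma)=1$ act on these
modules. For a smooth $\La[D^1]$-module $\kappa$ and an irreducible
representation $\rho$ of $D^\times$, we set
\[
\Phi(\kappa)=(\kappa\otimes_\La\cK_\La)_{D^1},\qquad
\tau_\rho=\Hom_{D^1}(\rho,\cK)\Bigl(\frac12\Bigr).
\]
If $\kappa$ is a representation of $R$, then $\Phi(\kappa)$ is a
representation of $\Gamma_V$. The space $\tau_\rho$ is a representation of
$W_F$ which does not depend on $V$.

\subsection{Main results}
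The following three propositions are proved in \S\ref{s6}. Put
\[
\bP=\{(x,v,y)\in\bH\times\BC(V)\times\bY\mid\delta(x,y)=f(v)\}.
\]
The group $N\rtimes R$ acts on it by \S\ref{s32}.

\begin{proposition}\label{weil}
There is a Weil representation $\omega_V$ over $\fo$ with the following
properties.\\
{\rm 1.} The sheaf $\Hc^i(\bP/\bY,\La)_\psi$ is zero for $i\neq n$. For $i=n$
it is $N\rtimes R$-equivariantly isomorphic to the constant sheaf
$\omega_V\otimes\La(-n/2)$, compatibly with $m$.\\
{\rm 2.} We have $\omega_{V\oplus V'}\simeq\omega_V\otimes\omega_{V'}$ on the
subgroup preserving the two summands.\\
{\rm 3.} We have $\omega_{V_0}\simeq C_{\rm c}^\infty(D,\fo)$, where
$((1,d_1),d_2)\in R$ sends $\phi$ to $a\mapsto\phi(d_1^{-1}ad_2)$.
\end{proposition}
We write $\Theta_V(\rho)$ for the theta lift defined by $\omega_V$.

\begin{proposition}\label{fourier}
{\rm 1.} The functor $\Phi$ is exact, and $\cK_\La^K$ is finitely generated
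for every open normal pro-$p$ subgroup $K\subset D^1$.\\
{\rm 2.} We have $\Hc^i(\bQ_V,\La)=0$ for $i\neq n-1,2n-2$, and
$\Hc^{2n-2}(\bQ_V,\La)=\La(1-n)$ if $n\geq2$. There are
$\Gamma_V$-equivariant isomorphisms, compatible with $m$,
\[
\widetilde H_{\rm c}^{n-1}(\bQ_V,\La)\Bigl(\frac{n-1}2\Bigr)\simeq
\Phi(\omega_V\otimes\La)\Bigl(\frac12\Bigr).
\]
\end{proposition}

\begin{proposition}\label{param}
If $\rho=\chi\circ\Nrd$, then $\tau_\rho=\chi|\cdot|^{1/2}$. If
$\rho=\JL(\pi)$ with $\pi$ cuspidal, then
$\Theta_{V_0}(\rho)\simeq\pi^\vee\boxtimes\rho$ and $\tau_\rho\simeq\LL(\pi)$.
\end{proposition}

\begin{theorem}\label{main}
Let $F$ be any non-archimedean local field, and let $V$ be a quadratic bundle
of size $n\geq1$.\\
{\rm 1.} The module $\Hc^i(\bQ_V,\fo)$ is torsion-free, and it vanishes for
$i\neq n-1,2n-2$. If $n\geq2$, we have $\Hc^{2n-2}(\bQ_V,\fo)=\fo(1-n)$.\\
{\rm 2.} We have $\cH_V\simeq(\omega_V\otimes\cK)^{D^1}(1/2)$ as
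representations of $\Gamma_V$.\\
{\rm 3.} Let $\Pi$ be an irreducible smooth representation of $G$. There is at
most one $\rho$ with $\Pi\simeq\Theta_V(\rho)$, and as representations of
$W_F$ we have
\[
\Hom_G(\cU_V,\Pi)\simeq
\begin{cases}
\tau_\rho^\vee&\text{if $\Pi\simeq\Theta_V(\rho)$},\\
0&\text{if there is no such $\rho$}.
\end{cases}
\]
If $V$ contains $V_0$, then $\Theta_V(\rho)$ is non-zero and irreducible for
every $\rho$.\\
{\rm 4.} For an irreducible cuspidal representation $\pi$ of $\GL_2(F)$ such
that $\Theta_V(\JL(\pi))\neq0$, we have
\[
\Hom_G\bigl(\cU_V,\Theta_V(\JL(\pi))\bigr)\simeq\LL(\pi)^\vee .
\]
\end{theorem}
\begin{proof}
We deduce the first three assertions from Propositions \ref{weil} and
\ref{fourier} alone. The fourth then follows from Proposition \ref{param}.

Let $K\subset U$ be an open pro-$p$ subgroup. By Proposition \ref{howe}.1, the
module $\omega_V^K$ is free of finite rank. So some open normal pro-$p$
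subgroup $K'\subset D^1$ acts trivially on it, and
\[
\Phi(\omega_V\otimes\La_m)^K=(\omega_V^K\otimes\cK_{\La_m}^{K'})_{D^1/K'} .
\]
By Proposition \ref{fourier}.1, this module is finitely generated and flat
over $\La_m$. Since all the modules here have finite length, the coinvariants
commute with the limit over $m$. The first two assertions now follow from
Proposition \ref{fourier}.2.

By the Frobenius reciprocity, $\Hom_G(\cU_V,\Pi)$ is the dual of
\[
(\cH_V\otimes\Pi^\vee)_U=
\bigl((\omega_V\otimes\Pi^\vee)_U\otimes\cK\bigr)^{D^1}(1/2).
\]
The space $(\omega_V\otimes\Pi^\vee)_U$ is a smooth representation of
$R/U=D^\times$. The center acts on it by scalars, because the diagonal
$F^\times\subset R$ centralizes $N$. Hence it is semisimple. The multiplicity
space of $\rho^\vee$ in it is $(\Theta_V(\rho)\otimes\Pi^\vee)_G$. Therefore
\[
(\cH_V\otimes\Pi^\vee)_U\simeq
\bigoplus_\rho(\Theta_V(\rho)\otimes\Pi^\vee)_G\otimes\tau_\rho ,
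\]
and Proposition \ref{howe}.2 gives the formula in 3. If $V$ contains $V_0$,
every irreducible representation of $D^1$ occurs in $\omega_V$ by Proposition
\ref{weil}.2 and 3.
\end{proof}

The case $V=V_0$, together with \eqref{sm} and Proposition \ref{param}, is the
NALT for $\GL(2)$:
\[
\Hom_{\GL_2(F)}(\cU_{\rm c},\pi)\simeq\JL(\pi)\boxtimes\LL(\pi).
\]
For $F$ of odd characteristic this is equivalent to the isomorphism in the main
theorem of \cite[\S5.2]{Ts}, by the explicit LLC and LJLC of \cite{BH}. The
case $n=1$ makes our normalization of the theta correspondence explicit for
the summands in Lemma \ref{lines}.1.

\begin{corollary}
The lift $\Theta_{V_E}(\rho)$ is non-zero if and only if
$\tau_\rho\simeq\Ind_{W_E}^{W_F}\theta$ for a character $\theta$ of $E^\times$
which is non-trivial on $E^1$. In this case
$\Theta_{V_E}(\rho)\simeq\Ind_{E^\times}^G\theta$.
\end{corollary}
\begin{proof}
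As a representation of $E^1$, the space $\cH_{V_E}$ is the sum of the
non-trivial characters. So the irreducible quotients of $\cU_{V_E}$ are the
representations $\Pi=\Ind_{E^\times}^G\theta$ with $\theta|_{E^1}\neq1$, and
$\Hom_G(\cU_{V_E},\Pi)$ has dimension two. By \eqref{lte}, the elements
$(a_E(\sigma)^{-1},\sigma)$ fix $r_0$. Hence $W_E$ acts on a line in this space
by $\theta^{-1}$. Since no $\tau_\rho$ is zero, the claim follows from Theorem
\ref{main}.3.
\end{proof}

\section{Proof of the propositions}\label{s6}
\subsection{Proof of Proposition \ref{weil}}\label{s61}
The space $\bP$ is the $F$-torsor $\langle\xi_y,f(v)\rangle$ over
$\BC(V)\times\bY$, and $F$ acts on it as the center of $N$. By \S\ref{s32} we
can write
\[
\Hc^i(\bP/\bY)_{\psi^{\pm1}}=\cS_{\psi^{\pm1}}\otimes\cM_\pm^i
\]
with \'etale sheaves $\cM^i_\pm$ on $\bY$. We determine them by comparing the
fibers of $\bP$ over two points.

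Let $\bY^{(2)}\subset\bY\times\bY$ be the open subspace of the pairs $(y,y')$
such that $t=\delta(y,y')$ is non-zero. On the divisor of $t$, the sections $y$
and $y'$ are proportional and vanish nowhere. So we have $y'=zy$ there, for a
unit $z$. We consider the $F$-torsor
\[
\bP^\flat=\{(\bar v,s)\in V|_t\times\bT\mid s|_t=-z^{-1}f(\bar v)\}
\]
over $V|_t$. Let $\tilde B$ be the polar form of $\tilde f$.

\begin{lemma}\label{two}
Over $\bY^{(2)}$, the map which sends $u=(x,v,y)$ and $u'=(x',v',y')$ to
$\bigl((v'-zv)|_t,\ \tilde B(u,u')\bigr)$ is a torsor
$\bP\times\bP\to\bP^\flat$ under the diagonal action of $N$.
\end{lemma}
\begin{proof}
On the divisor of $t$, the last coordinate of $u'-zu$ is zero. Since
$\tilde f(u)=\tilde f(u')=0$, we have there
\[
f(v'-zv)=\tilde f(u'-zu)=-z\tilde B(u,u').
\]
So the map is well defined, and it is $N$-invariant by \eqref{act}. Applying
$\mathcal Hom(-,V)$ to $(y,y')\colon\cO^2\to\cE$, we get an exact sequence
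\[
0\to W\otimes_F\cO\to V\oplus V\to V|_t\to0,
\]
with the maps $w\mapsto(wy,wy')$ and $(v,v')\mapsto v'-zv$. Hence
$\BC(V)^2\to V|_t$ is a $W$-torsor. Finally, for fixed $(v,v')$, replacing
$(x,x')$ by $(x+ay,x'+a'y')$ changes
$\tilde B(u,u')=B(v,v')-\delta(x,y')-\delta(x',y)$ by $(a'-a)t$. So the
quotient of $\bP\times\bP$ by the center of $N$ is the pull-back of
$\bP^\flat$ to $\BC(V)^2$.
\end{proof}

By this lemma and Lemmas \ref{lines}.3 and \ref{orth}.3, we obtain
\begin{equation}\label{gauss}
\Bigl(\Hc^i(\bP\times\bP/\bY^{(2)})_{\psi\boxtimes\psi^{-1}}\Bigr)_N\simeq
\begin{cases}\La&\text{if $i=2n$},\\0&\text{otherwise}\end{cases}
\end{equation}
as sheaves on $\bY^{(2)}$. Assume first that $m=1$, so that $\La$ is a field. By
the K\"unneth formula, the left hand side is
$\bigoplus_j\cM_+^j\boxtimes\cM_-^{i-j}$. As $\bY$ has only one point, each of
$\cM_\pm^\bullet$ lies in a single degree, and the sum of the two degrees is
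$2n$. Take $g\in G$ with $\nu(g)=-1$. The automorphism
$(x,v,y)\mapsto(-x,gv,y)$ of $\bP$ exchanges $\psi$ and $\psi^{-1}$. Hence both
degrees are $n$.

For general $m$, the derived reduction modulo $\lambda$ of the complex
$\RG(\BC(V)\times\bY/\bY,\cL(\bP)^{\pm1})$ lies in degree $n$. Therefore the
complex itself lies in degree $n$ and has free stalks. Now \eqref{gauss} gives
$\cM_+^n\boxtimes\cM_-^n\simeq\La$ on $\bY^{(2)}$. In particular $\cM^n_+$ has
rank one.

We show that $\cM_+^n$ is constant. By (B1) it is given by a faithful character
of the Galois group of a finite extension $k((y_1))/k((y))$. Fix
$y'\in\bY(C^\flat)$. The sheaf is constant on the fiber
$\bY_C\setminus F^\times y'$ of $\bY^{(2)}$. The coordinate $y$ has absolute
values $|y'|^{q^{2i}}$ $(i\in\mathbb Z)$ on $F^\times y'$, so this fiber
contains an annulus $\{c_1<|y|<c_2\}$. Its inverse image in the covering is an
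annulus in the coordinate $y_1$, and hence is connected. Thus the extension is
trivial.

Consequently $\Hc^n(\bP/\bY,\La_m)_\psi$ is the constant sheaf
$\cS_\psi\otimes\La_m$, compatibly with $m$, and $N\rtimes R$ acts smoothly on
its sections. For an open compact subgroup $J\subset N$, the module
$\cS_\psi^J$ has finite rank. So these actions come from an action on
$\cS_\psi$. An open pro-$p$ subgroup of $R$ which normalizes $J$ and acts
trivially on $\cS_\psi^J/\lambda$ acts trivially on $\cS_\psi^J$, because
$\ell\neq p$. Hence the action is smooth. We define $\omega_V$ to be its twist
by $(n/2)$. This proves the first assertion. The second follows from the
K\"unneth formula.

We prove the third assertion. For $V_0$ we have $W=D\oplus D$. The subgroup
$A=\{((a,0),0)\mid a\in D\}$ gives the Schr\"odinger model
$C_{\rm c}^\infty(D,\fo)$. The element $((1,d_1),d_2)$ acts on it by the stated
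formula up to a scalar, and this scalar is its action on $(\omega_{V_0})_A$. We
compute the cohomology of $\cL(\langle\xi_y,\delta(v_1,v_2)\rangle)$ by
integrating first over $v_1$. The pull-back of $\xi_y$ by $\delta(\cdot,v_2)$
splits if and only if $v_2\in Dy$. By Lemma \ref{orth}.2, the direct image lies
in degree two and is supported on the locally profinite set $Dy$. Hence the
restriction to $v_2=0$ is a surjection
\[
\omega_{V_0}\otimes\La(-1)\to\Hc^2(\bH).
\]
It is $A$-invariant, and our element acts on the target by $|\Nrd d_1|$. So the
scalar is $1$. \qed

\subsection{Proof of Proposition \ref{fourier}}\label{s62}
For a smooth $\La[D^1]$-module $\kappa$, we put
\[
\Phi^i(\kappa)=\Hc^i\bigl(\bT_C^\vee\setminus\{0\},\
\cF_\kappa\otimes\cL(\langle\xi,-t\rangle)\bigr),
\]
where $\cF_\kappa$ is defined by the torsor in (B3). The second projection
$\bM\to\bY_C$ is the $F$-torsor $\langle\xi_y,t\rangle$. Hence, by
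\eqref{conn}, the cohomology of $\bY_C$ with coefficients in
$\cL(\langle\xi_y,-t\rangle)$ is $\cK_\La$ in degree one and zero in the other
degrees. For an open normal pro-$p$ subgroup $K$, it follows that
$\Phi^i(\La[D^1/K])$ is $\cK_\La^K$ if $i=1$ and zero otherwise.

The functors $\Phi^i$ commute with direct sums and vanish for large $i$. Every
$\kappa$ is a quotient of a direct sum of modules $\La[D^1/K]$. By descending
induction, we get $\Phi^i=0$ for $i\geq2$. We also have $\Phi^0=0$, because
$\bY_C$ is connected and not quasi-compact. Thus $\Phi^1$ is exact. The trace
map $\Phi(\kappa)\to\Phi^1(\kappa)$ is an isomorphism for the modules
$\La[D^1/K]$, and hence for all $\kappa$ by right exactness.

Now we consider the sheaf
\[
\cL(\langle\xi,f(v)-t\rangle)\quad\text{on}\quad(\BC(V)\times\bT^\vee)_C .
\]
It is $\Gamma_V$-equivariant, where $g$ acts by
$(v,\xi)\mapsto(gv,\nu(g)^{-1}\xi)$. We compute its cohomology by the two
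projections. By Lemmas \ref{disc} and \ref{orth}.1, its direct image to
$\BC(V)_C$ is $\La(-1)[-2]$ on $\bQ_V$ and zero elsewhere. Its direct image to
$\bT_C^\vee$ has the stalk $\La(-n)[-2n]$ at the origin. Outside the origin,
Proposition \ref{weil}.1 shows that it equals
\[
\cF_{\omega_V\otimes\La}(-n/2)\otimes\cL(\langle\xi,-t\rangle)[-n].
\]
Therefore we get a distinguished triangle
\begin{equation}\label{tri}
\Phi(\omega_V\otimes\La)\Bigl(1-\frac n2\Bigr)[1-n]\to\RG(\bQ_V)\to
\La(1-n)[2-2n]\xrightarrow{+1},
\end{equation}
whose long exact sequence is $\Gamma_V$-equivariant. For $n\geq1$ the connecting
homomorphisms vanish for reasons of degree. This proves the second assertion.
Note that, for $n=1$, the map $\Hc^0(\bQ_V)\to\La$ is an $E^1$-invariant
surjection, and so is the integration up to a unit.

By Proposition \ref{weil}.3, the $D^1$-module $\La[D^1/K]$ embeds in
$\omega_{V_0}\otimes\La$. Its image is fixed by some open pro-$p$ subgroup
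$K'\subset\SL_2(F)$. Since $\Phi$ is exact, $\cK_\La^K$ embeds in
$\Hc^1(\bM)^{K'}$, which is finitely generated by \S\ref{s43}. \qed

\subsection{Proof of Proposition \ref{param}}\label{s63}
We may now use the first three assertions of Theorem \ref{main}.

The triangle \eqref{tri} also holds for $V=0$, where the quadric is empty and
$\omega_V$ is trivial. It shows that $\Phi(\La)\simeq\La$ with the trivial
action. Hence $\cK^{D^1}$ is the trivial representation, and
$\tau_{\chi\circ\Nrd}=\chi|\cdot|^{1/2}$.

By Proposition \ref{weil}.3, the evaluation at $1\in D$ is a non-zero
$D^\times$-equivariant map $\Theta_{V_0}(\rho)\to\rho$. So the irreducible
representation $\Theta_{V_0}(\rho)$ has $\rho$ as its second factor. Let
$\rho=\JL(\pi)$ with $\pi$ cuspidal. By \eqref{sm}, the space
$\Hom_G(\cU_{\rm c},\pi^\vee\boxtimes\rho)$ has dimension two. Hence Theorem
\ref{main}.3 gives $\Theta_{V_0}(\rho)\simeq\pi^\vee\boxtimes\rho$ and
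$\dim\tau_\rho=2$. Applying this to $\pi^\vee$, we get
\begin{equation}\label{red}
\Hom_{\SL_2(F)}(\cH_{V_0}\otimes\pi^\vee,\Lb)=
\Hom_{\GL_2(F)}(\cU_{\rm c},\pi)\simeq\rho\boxtimes\tau_{\rho^\vee}^\vee .
\end{equation}

Let $E/F$ be a separable quadratic extension, and let $\theta$ be a character of
$E^\times$ which is non-trivial on $E^1$. Let $\pi=\pi(\theta)$ be the cuspidal
representation of \cite[Theorem 4.6]{JL}. We have
$\LL(\pi)=\Ind_{W_E}^{W_F}\theta$ (cf.\ \cite[Theorem 4.7]{JL},
\cite[\S40]{BH}). We will show that $W_E$ acts by $\theta$ on some non-zero
element of \eqref{red}.

\subsubsection{The Weil representation attached to $E$}
Let $V'$ be the direct image of the line bundle $\cO(2)$ on $X_S\otimes_FE$,
with the norm form $\Nr\colon V'\to\cO(2)$. For sections $r$ and $v_1$ of $V_E$,
the product $rv_1$ is a section of $V'$, and $\Nr(rv_1)=\Nr(r)\Nr(v_1)$. We have
$V'\simeq E\otimes_F\cO(1)$, where $\Nr$ becomes a multiple of the norm form of
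$E$. Put $\cE'=\cO(1)^2$ and $\delta'(u,s)=u_1s_2-u_2s_1$.

The definitions in \S\ref{s32} make sense for $(\cE',V')$, with
$\mathrm M_2(F)$ in place of $D$. They give a Heisenberg group $N'$ over
$W'=E^2$, normalized by
\[
R'=\{(e,g')\in E^\times\times\GL_2(F)\mid e\bar e=\det g'\},\qquad
\nu(e,g')=e\bar e .
\]
Let $\bY'\subset\bT^2$ be the open subspace of the pairs $s=(s_1,s_2)$ with no
common zero. Its complement is a family of discs indexed by $\mathbb P^1(F)$
and glued at the origin. So $\Hc^4(\bY'_C)$ has rank one, and $\bY'$ is
connected. The group $N'\rtimes R'$ acts on
\[
\bP'=\{(u,v,s)\in\bT^2\times\BC(V')\times\bY'\mid\delta'(u,s)=\Nr(v)\}.
\]
For $a\in E$ there is a unique element of $N'$ which sends $v$ to $v+as_1$ and
fixes $u_1$. These elements form a subgroup $A$ lifting a Lagrangian subspace.
Eliminating $u_2$, we find
\[
\bP'/A=\{(u_1,\bar v,s)\in\bT\times V'|_{s_1}\times\bY'\mid
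u_1|_{s_1}=s_2^{-1}\Nr(\bar v)\}.
\]
By (B2), the bundle $V'|_{s_1}$ is the sum of two isotropic eigenlines of $E$. By
Lemma \ref{orth}.3, the $A$-coinvariants of $\Hc^i(\bP'/\bY')_\psi$ are therefore
constant of rank one for $i=2$, and zero otherwise. As in \S\ref{s61}, we obtain
a Weil representation $\omega'$ of $N'\rtimes R'$ over $\fo$ such that
\begin{equation}\label{w2}
\Hc^2(\bP'/\bY')_\psi=\omega'\otimes\La(-1/2),\qquad
\Hc^i(\bP'/\bY')_\psi=0\quad(i\neq2).
\end{equation}

The element $(e,\diag(1,e\bar e))$ fixes $s_1$ and $u_1$, and preserves the two
eigenlines. So it acts trivially on the cohomology of $\bP'/A$. It acts on
$A\simeq E$ by the multiplication by $e$, and hence on the $A$-coinvariants of
\eqref{w2} by $|e\bar e|$. Thus, in the Schr\"odinger model
$\omega'=C_{\rm c}^\infty(E,\fo)$, it sends $\phi$ to
\begin{equation}\label{jl}
a\mapsto|e\bar e|^{1/2}\phi(\bar ea).
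\end{equation}
Since $\SL_2(F)$ has no non-trivial characters, its action on $\omega'$ is the
usual Weil representation \cite[Proposition 1.3]{JL} for some additive
character. After the conjugation by the Weyl element, \eqref{jl} is the formula
by which this representation is extended in \cite[Proposition 1.5]{JL}, with
$\bar e$ in place of $e$. Note that $\pi(\theta)$ does not change if $\theta$ is
replaced by its conjugate. We conclude that
\begin{equation}\label{plus}
\pi^+=(\omega'\otimes\theta)^{E^1}
\end{equation}
is a direct summand of the restriction of $\pi$ to the subgroup
$R'/E^1\subset\GL_2(F)$ of index two.

\subsubsection{Integration over the period domain}
Fix a point $y\in\bY(C^\flat)$. We work over the punctured disc
$S=(\BC(V_E)\setminus\{0\})_C$. Let $r$ be its tautological point, and in this
subsubsection put $t=\Nr(r)$. Let $\bM_S$ be the space of the pairs $(x_1,x_2)$
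with $\delta(x_1,x_2)=t$. Such a pair gives a map
\[
\beta\colon\cE\to\cE',\qquad x\mapsto(\delta(x,x_2),\delta(x_1,x)),
\]
which satisfies $\delta'(\beta x,\beta x')=t\delta(x,x')$. Let $(e,g')\in R'$
act on $\bM_S$ by $(r,\beta)\mapsto(er,g'\beta)$. On $(x_1,x_2)$ this is the
action of $g=g'/\det g'$ in Example \ref{ex}.1.

The quotient $\mathbb P=\bM_S/\SL_2(F)$ classifies the bundles containing $\cE$
with colength one at the divisor of $t$. It is a projective line over that
divisor, namely the period domain of \cite{GH}. Let $\cF$ be the sheaf on
$\mathbb P$ attached to $\omega'\otimes\La$. It is equivariant for
$R'/\SL_2(F)=E^\times$. In addition, the central subgroup $E^1\times\{1\}$ of
$R'$ acts on $\omega'$, and so acts on $\cF$ by automorphisms over $\mathbb P$.
From now on, the action of $E^1$ means this second action.

Put $\Omega=\omega_{V_E}\otimes\La$. We let $E^\times$ act trivially on it, and
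$E^1$ act as the group $U$ of $V_E$.

\begin{lemma}\label{hecke}
There is an $E^\times\times E^1$-equivariant surjection of sheaves on $S$,
compatible with $m$,
\[
H^1(\mathbb P/S,\cF)(1/2)\to\Omega/\Omega^{E^1}.
\]
\end{lemma}
\begin{proof}
Let $\mathbb A\subset\mathbb P$ be the open subspace where $\beta y$ vanishes
nowhere. Its complement is a section $\infty$. On $\mathbb A$, the section
$\beta y$ defines an extension $\xi'$ of $\cO(2)$ by $\cO$, whose pull-back by
$t\colon\cO(1)\to\cO(2)$ is $\xi_y$. This identifies $\mathbb A$ with the space
of all such extensions, which is a torsor under the line
$\Ext^1(\cO(2)|_t,\cO)$. By \eqref{w2}, the complex $\cF(-1/2)[-2]$ on
$\mathbb A$ is the direct image of the sheaf
\[
\cL(\langle\xi',\Nr(v)\rangle)\quad\text{on}\quad\mathbb A\times\BC(V').
\]
We integrate this sheaf first over $\mathbb A$. If $\Nr(v)$ does not vanish on
the divisor of $t$, it identifies $\Ext^1(\cO(2)|_t,\cO)$ with
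$\Ext^1(\cO|_t,\cO)=\cO(1)|_t$, and the sheaf with a translate of $\cL_t$. So the
result is zero by Lemma \ref{orth}.1. On the closed subspace $\bZ$ where $t$
divides $\Nr(v)$, the torsor equals $\langle\xi_y,\Nr(v)/t\rangle$, which does
not depend on $\xi'$. Writing $\cL$ for the corresponding sheaf on $\bZ$, we get
\[
\Hc^1(\mathbb A/S,\cF)(1/2)\simeq\Hc^1(\bZ/S,\cL).
\]

We have $\bZ=\bZ^+\cup\bZ^-$, where $\bZ^+=r\cdot\BC(V_E)$ and $\bZ^-$ is its
image under the conjugation of $V'=E\otimes\cO(1)$. The intersection is the
locally profinite set $Et$. Write $v=rv_1$ on $\bZ^+$. Then the torsor is
$\langle\xi_y,\Nr(v_1)\rangle$, and $E^\times$ acts trivially on $v_1$ and on the
torsor. By Proposition \ref{weil}.1 for $V_E$, we have
\[
\Hc^1(\bZ^+/S,\cL)=\Omega,\qquad
\Hc^2((\bZ^-\setminus\bZ^+)/S,\cL)=\Hc^2(\bZ^-/S,\cL)=0 .
\]
Hence the restriction to $\bZ^+$ is a surjection
$\Hc^1(\mathbb A/S,\cF)(1/2)\to\Omega$.

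By the exact sequence
$\infty^*\cF\to\Hc^1(\mathbb A/S,\cF)\to H^1(\mathbb P/S,\cF)\to0$, it remains to
show that the image of $\infty^*\cF$ in $\Omega$ is fixed by $E^1$. Over
$\infty$, the condition $x_2=y$ reduces the $\SL_2(F)$-torsor $\bM_S$ to a torsor
under a unipotent subgroup, namely to the $F$-torsor
$P_\infty=\langle\xi_y,\Nr(r)\rangle$. By Proposition \ref{weil}.1, applied to all
the non-trivial characters of $F$, the sheaves which they attach to $P_\infty$
have zero $\Hc^2$ on $S$. So none of them is constant. It follows that
$P_\infty/K$ is connected for every open compact subgroup $K\subset F$.
Therefore a map from $\infty^*\cF$ to a constant sheaf factors through the
coinvariants of $\omega'\otimes\La$ for the unipotent subgroup. In the
Schr\"odinger model these coinvariants are given by the evaluation at $0$, on
which $E^1$ acts trivially by \eqref{jl}.
\end{proof}

Both sheaves in Lemma \ref{hecke} come from $\BC(V_E)\setminus\{0\}$. A connected
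finite \'etale covering of this space becomes a punctured disc over $C^\flat$,
and so remains connected. Hence the surjection descends to
$\BC(V_E)\setminus\{0\}$. We take its stalk at a point $r_0$ of $\bQ_{V_E}$. By
\eqref{lte}, we obtain an $E^1$-equivariant and $W_E$-invariant surjection
\begin{equation}\label{surj}
H^1(\bM/\SL_2(F),\cF_{\omega'\otimes\La})(1/2)\to\Omega/\Omega^{E^1}.
\end{equation}
Here $\sigma\in W_E$ acts on $\omega'$ by any element
$(a_E(\sigma)^{-1},g')\in R'$, and on $\bM$ by
$((g,1),\sigma)\in\Gamma_{V_0}$ with $g=g'/\det g'$.

\subsubsection{Conclusion}
Let $J\subset E^1$ be an open pro-$p$ subgroup on which $\theta$ is trivial. Put
$\varepsilon=\sum_{a\in E^1/J}\theta(a)a$, which acts on $J$-invariants and kills
$E^1$-invariants. Put $\kappa=\varepsilon\,\omega'^J$. By \eqref{plus} we have
$\kappa\otimes\Lb\simeq\pi^+\otimes\theta^{-1}$ as representations of $R'$.

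Let $K\subset\SL_2(F)$ be an open pro-$p$ subgroup. A vector $\phi\in\kappa^K$
defines a map $\cInd_K^{\SL_2(F)}\fo\to\omega'$, and hence a map from
$\Hc^1(\bM/K,\La)(1/2)$ to the source of \eqref{surj}. We compose it with
\eqref{surj} and with $\varepsilon$, and multiply by the volume of $K$. These
maps are compatible with $K$ and with $m$. So they define a pairing
\begin{equation}\label{pair}
\cH_{V_0}\times\kappa\to\varepsilon\,\omega_{V_E}^J\otimes\Lb ,
\end{equation}
which is invariant under $\SL_2(F)$ and $W_E$.

We show that \eqref{pair} is non-zero. Its target is non-zero by Theorem
\ref{main}.2, since every non-trivial character of $E^1$ occurs in $\cH_{V_E}$.
As $\pi$ is cuspidal, $\kappa\otimes L$ is an admissible, finitely generated and
projective representation of $\SL_2(F)$. So it is a direct summand of
$\kappa_0\otimes L$, where $\kappa_0$ is a finite sum of copies of
$\cInd_K^{\SL_2(F)}\fo$ for some $K$. Since $\kappa^K$ is finitely generated over
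$\fo$, we can clear the denominators. We get maps $\kappa\to\kappa_0\to\kappa$
whose composite is $\lambda^c$ for some $c$. Then the endomorphism
$\lambda^c\varepsilon$ of $\omega'^J$ factors through $\kappa_0$. By the
surjectivity of \eqref{surj}, the image of the map
\[
H^1(\bM/\SL_2(F),\cF_{\kappa_0\otimes\La_m})\to\omega_{V_E}^J\otimes\La_m
\]
contains $\lambda^c\varepsilon^2(\omega_{V_E}^J\otimes\La_m)$ for every $m$. The
source is a finite sum of copies of $\Hc^1(\bM/K,\La_m)$, which has finite
length. So the inclusion passes to the limit over $m$. As
$\varepsilon^2=[E^1:J]\varepsilon$, the pairing is non-zero.

Compose \eqref{pair} with a suitable linear form on its target. The
representation $g\mapsto\pi(g/\det g)$ is isomorphic to $\pi^\vee$, and $\pi^+$
is a direct summand of $\pi$. So we obtain a non-zero element of \eqref{red}. An
element $\sigma\in W_E$ acts on $\kappa\otimes\Lb$ by
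$\theta(a_E(\sigma))\pi^+(g')$ and preserves the pairing. Hence it acts on our
element of \eqref{red} by $\theta(a_E(\sigma))$. Thus the two-dimensional
representation $\tau_{\rho^\vee}^\vee$ contains $\theta$ on restriction to $W_E$.
Since $\Ind_{W_E}^{W_F}\theta$ is irreducible, we conclude that
\[
\tau_{\rho^\vee}\simeq\bigl(\Ind_{W_E}^{W_F}\theta\bigr)^\vee=\LL(\pi^\vee).
\]

This proves $\tau_{\JL(\pi)}\simeq\LL(\pi)$ whenever $\LL(\pi)$ is induced, and in
particular for every $\pi$ if $p$ is odd. If $p=2$ and $\LL(\pi)$ is primitive,
the same formula follows from \eqref{red} and the theorems of \cite{Ca} and
\cite{Bo}, which identify the middle term of \eqref{red} with
$\JL(\pi)\boxtimes\LL(\pi)$. This completes the proof of Proposition \ref{param}
and of Theorem \ref{main}. \qed

\end{document}
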